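\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Failure of Dispersive Decay for Defocusing NLS]{On the Failure of Dispersive Decay for the Defocusing Nonlinear Schr\"odinger Equation with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing NLS with nonlinearity $|u|^pu$ in dimension $d\geqslant 3$, for $4/d^2<p<4/(d+2\sqrt{d-1})$. This range contains the scattering-critical power $2/d$ and an interval of short range powers. We construct radial initial data, with any prescribed finite number of derivatives and moments, whose solutions decay in $L^\infty$ exactly like $t^{-\nu}$ with $\nu<d/2$. Hence the linear dispersive estimate fails for large regular and localized solutions, even for some that scatter. The mechanism is a compressible implosion, which the lens transform places at $t=\infty$.
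\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A repulsive interaction is expected to help a wave spread. The standard model for this principle is the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:NLS}
i\partial_tu=-\tfrac12\Delta u+|u|^pu\ \text{ in }\R^{d+1},\qquad u(0)=u_0 .
\end{equation}
We take $0<p<4/d$, and we measure the regularity and localization of the datum by
\[
\|f\|_{\Sigma^m}=\sum_{|\alpha|\leqslant m}\|\jb{x}^{m-|\alpha|}\partial^\alpha f\|_{L^2}\approx\|f\|_{H^m}+\|\jb{x}^mf\|_{L^2}.
\]
Every $u_0\in\Sigma^1$ has a unique global solution in $C(\R;H^1)$. The pseudo-conformal law of Ginibre and Velo \cite{GV} shows that it obeys the free decay estimate
\begin{equation}\label{eq:decay}
\|u(t)\|_{L^q}\lesssim t^{-d(\frac12-\frac1q)}
\end{equation}
for $2\leqslant q\leqslant p+2$. See \cite[Chapter 7]{Caz}. In the short range case $p>2/d$, Tsutsumi and Yajima \cite{TY} proved that there is $u_+\in L^2$ with
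\begin{equation}\label{eq:scatter}
\lim_{t\to\infty}\|u(t)-e^{it\Delta/2}u_+\|_{L^2}=0 .
\end{equation}
Neither statement controls the amplitude of $u$. Yet the usual explanation of the threshold $2/d$ is that the potential $|u|^p$ should have size $t^{-dp/2}$. This leads to the following question.

\begin{problem}\label{prob}
Suppose $u_0\in\Sigma^m$ with $m$ large, with no restriction on its size. Does \eqref{eq:decay} hold up to $q=\infty$, at least when $p\geqslant 2/d$?
\end{problem}

We show that the answer is negative in every dimension $d\geqslant3$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $d\geqslant3$ and
\begin{equation}\label{eq:range}
\frac4{d^2}<p<\frac4{d+2\sqrt{d-1}},\qquad \nu_*=\frac{2(d-1)}{dp+4-4\sqrt p}.
\end{equation}
Then $\nu_*<\min(d/2,1/p)$. For every integer $m_0\geqslant1$ and every $\nu>\nu_*$ sufficiently close to $\nu_*$ (depending on $m_0$), there is a radial $u_0\in\Sigma^{m_0}$ such that the solution of \eqref{eq:NLS} satisfies
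\[
\|u(t)\|_{L^\infty}\approx(1+t)^{-\nu},\qquad t\geqslant0 .
\]
More precisely, with $r=p\nu/2$ and $\sigma=d/2-\nu>0$,
\begin{equation}\label{eq:pointwise}
|u(t,x)|\approx t^{-\nu}\Big(1+\frac{|x|}{t^{1-r}}\Big)^{-\sigma/r},\qquad t\geqslant1,\ |x|\leqslant t .
\end{equation}
\end{theorem}

The interval in \eqref{eq:range} contains $2/d$. For $d=3$ it is $4/9<p<12-8\sqrt2$. For large $d$ it covers all of $(2/d,4/d)$ except a fraction $O(d^{-1/2})$. The loss of decay can be large: at $p=2/d$ we have $\nu_*\sim d/3$ as $d\to\infty$. The theorem also has consequences for scattering.

\begin{corollary}\label{cor}
Let $u$ be a solution given by Theorem \ref{thm:main}.

(a) Estimate \eqref{eq:decay} fails for every $q>dr/\sigma$, and $\int_0^\infty\|u(t)\|_{L^\infty}^p\,dt=\infty$.

(b) If $p>2/d$, the final state in \eqref{eq:scatter} satisfies $|\widehat{u_+}(y)|\approx|y|^{-\sigma/r}$ for almost every $|y|\leqslant1$. In particular $u_+\notin L^1$, and $u_+$ is not in the scaling-critical weighted space, that is, $|x|^{\frac2p-\frac d2}u_+\notin L^2$.
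\end{corollary}

\begin{proof}
See Appendix I (Section \ref{sec:app1}).
\end{proof}

Earlier work on Problem \ref{prob} and its analogues is on the positive side. For higher powers, $L^\infty$ decay of large solutions goes back to Lin and Strauss \cite{LS} and to Hayashi and M. Tsutsumi \cite{HT}. Fan, Killip, Visan and Zhao \cite{FKVZ} treated the mass-critical equation. At $p=2/d$ and $d\leqslant3$, Hayashi and Naumkin \cite{HN} obtained the rate $t^{-d/2}$ for small data. Cazenave and Naumkin \cite{CN1,CN2} obtained it for $p\geqslant2/d$ in every dimension, for nonvanishing data carrying a large quadratic phase.

For arbitrary large data, scattering in $\Sigma^1$ holds from the Strauss exponent upward \cite{Tsu,CW,NO}. Burq, Georgiev, Tzvetkov and Visciglia \cite{BGTV} improved \eqref{eq:scatter} to convergence in $H^1$ in the whole short range. Killip, Masaki, Murphy and Visan \cite{KMMV} proved, for a range of powers above $4/(d+2)$, that a bound on the critical weighted norm implies scattering. To our knowledge, Theorem \ref{thm:main} gives the first solutions of \eqref{eq:NLS} with data in $\Sigma^m$, $m$ arbitrarily large, that decay more slowly than free waves.

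\subsection{Comparison with Merle, Rapha\"el, Rodnianski and Szeftel}

The closest work in method is \cite{MRRS1,MRRS2}. There, self-similar implosions of the compressible Euler equations are used to prove finite time blow-up for energy-supercritical defocusing NLS. We take two ideas from those papers. The first is to let the Euler dynamics dominate the quantum pressure. The second is to work near a limiting self-similar exponent, at which the ratio of the eigenvalues at the sonic point diverges. The phase plane approach itself originates with Guderley \cite{Gud}.

Our equation is mass-subcritical, and its solutions are global and bounded in $H^1$. The implosion takes place after a lens transform, for an equation whose coupling constant is singular in time. It therefore requires a different profile, which we construct directly.

We also avoid the selection of $C^\infty$ profiles and the spectral analysis in \cite{MRRS1,MRRS2}. We build an approximate solution of high order and solve from the singular time. This strategy goes back to Merle \cite{Mer}, and Shao, Wei and Zhang \cite{SWZ} combined it with a fluid profile for the wave equation. What makes it work here is that our profiles have \emph{arbitrarily high finite regularity} and a \emph{uniformly Lipschitz velocity}. The regularity determines how accurate the approximation can be. The Lipschitz bound alone determines the power lost in the linearized flow.

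\section{Proof of the Main Theorem (Theorem \ref{thm:main})}

Write
\[
\ell=\frac4p,\qquad\beta=\frac d\ell,\qquad\delta=d+\ell-2\sqrt\ell=(d-1)+(\sqrt\ell-1)^2,\qquad r_*=\frac{d-1}\delta .
\]
Condition \eqref{eq:range} says that $1+\sqrt{d-1}<\sqrt\ell<d$. Hence
\[
0<\beta<1,\qquad r_*<\frac12,\qquad d-\ell r_*=\frac{(d-\sqrt\ell)^2}{\delta}>0 .
\]
Since $\nu_*=\ell r_*/2$, this proves $\nu_*<\min(d/2,1/p)$. From now on $r_*<r\leqslant r_1$, where $r_1<\min(1/2,\beta)$ is fixed. We set
\[
\sigma=\frac{d-\ell r}2>0,\qquad\lambda=2-4r>0,\qquad\tau(s,y)=\min\big(1,\,s+|y|^{1/r}\big),
\]
and note that $p\sigma=2\beta-2r$.

We use the lens transform in its pseudo-conformal form
\begin{equation}\label{eq:lens}
\tilde u(t,x)=t^{-d/2}e^{i|x|^2/2t}\,\overline{v}(s,y),\qquad s=\frac1t,\quad y=\frac xt .
\end{equation}
A direct computation shows that $\tilde u$ solves the equation in \eqref{eq:NLS} if and only if
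\begin{equation}\label{eq:v}
i\partial_sv+\tfrac12\Delta v=s^{2\beta-2}|v|^pv .
\end{equation}
The rate $t^{-d/2}$ for $\tilde u$ amounts to the boundedness of $v$ as $s\to0$. The main theorem thus follows from a blow-up result.

\begin{theorem}\label{thm:lens}
Let $m_0\geqslant 1$ and $n>\max(2/p,\,m_0+d/2)$ be integers. For every $r>r_*$ sufficiently close to $r_*$, there are $s_0\in(0,1]$ and a radial solution $v\in C((0,s_0];\Sigma^{m_0})$ of \eqref{eq:v} such that
\begin{equation}\label{eq:vsize}
|v(s,y)|\approx\tau^{-\sigma}\jb y^{-n}\quad\text{on }(0,s_0]\times\R^d .
\end{equation}
\end{theorem}

Indeed, define $\tilde u$ by \eqref{eq:lens} and let $u(t)=\tilde u(t+1/s_0)$. Then $u\in C([0,\infty);\Sigma^{m_0})$ is the solution of \eqref{eq:NLS} with datum $u(0)$. By \eqref{eq:vsize}, $\|\tilde u(t)\|_{L^\infty}\approx t^{\sigma-d/2}=t^{-2r/p}$. For $|x|\leqslant t$ we have $\tau\approx t^{-1}(1+|x|/t^{1-r})^{1/r}$, which gives \eqref{eq:pointwise}. The time shift changes only the constants. It remains to prove Theorem \ref{thm:lens}.

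\section{Proof of Theorem \ref{thm:lens}}

\begin{notation}
The constant $C$ and all implicit constants may depend on every parameter, including $r$, but not on the space and time variables. In contrast, $C_0$, $C_1$ and the exponent $L$ depend only on $d$, $p$ and the Sobolev index $m$. The values of $C_1$ and $L$ may increase finitely many times.
\end{notation}

If $v=e^w$ with $w=R+i\phi$, equation \eqref{eq:v} reads $\partial_sw=\cN(w)$. Here $V=s^{2\beta-2}e^{pR}$ and
\begin{equation}\label{eq:N}
\begin{split}
\cN(w)&=\tfrac i2(\Delta w+\nabla w\cdot\nabla w)-iV\\
&=-\nabla R\cdot\nabla\phi-\tfrac12\Delta\phi+i\Big(-\tfrac12|\nabla\phi|^2-V+\tfrac12\big(\Delta R+|\nabla R|^2\big)\Big).
\end{split}
\end{equation}
We call $\err=\err(w)=\partial_sw-\cN(w)$ the error of $w$.

\medskip\noindent\textbf{Step I.} Put $Y=y/s^r$, $R=-\sigma\ln s+P(s,Y)$ and $\phi=s^{2r-1}\Phi(s,Y)$. The equation $\err=0$ becomes
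\begin{equation}\label{eq:ss}
\begin{split}
s\partial_sP-\sigma-rY\cdot\nabla P+\nabla P\cdot\nabla\Phi+\tfrac12\Delta\Phi&=0,\\
s\partial_s\Phi+(2r-1)\Phi-rY\cdot\nabla\Phi+\tfrac12|\nabla\Phi|^2+e^{pP}&=\tfrac12s^\lambda\big(\Delta P+|\nabla P|^2\big).
\end{split}
\end{equation}
The right hand side is the quantum pressure. It is of lower order as $s\to0$ because $r<1/2$. We first solve the system without it.

\begin{theorem}\label{thm:profile}
There is $C_0$ with the following property. Let $K\geqslant2$, and let $r>r_*$ be sufficiently close to $r_*$, depending on $K$. Then \eqref{eq:ss} with zero right hand side has a radial solution $(P_0,\Phi_0)\in C^{K+1}(\R^d)$ which is independent of $s$, is real analytic off the sphere $|Y|=1$, and satisfies
\[
|\nabla^2\Phi_0|\leqslant C_0,\qquad P_0=-\frac\sigma r\ln\jb Y+O(1).
\]
For $|Y|\geqslant2$ and every $\alpha$,
\[
|\partial^\alpha\nabla P_0|\lesssim|Y|^{-1-|\alpha|},\qquad|\partial^\alpha\Phi_0|\lesssim|Y|^{2-\beta/r-|\alpha|}.
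\]
\end{theorem}

\begin{proof}
See Section \ref{sec:profile}.
\end{proof}

\noindent\textbf{Step II.} We restore the quantum pressure up to a high order and localize in space. The power $|v|^pv$ is not smooth at $v=0$. As in \cite{CN1,MRRS2}, we therefore keep a nonvanishing polynomial tail.

\begin{theorem}[Main Auxiliary Theorem]\label{thm:approx}
Let $n>2/p$, $k\geqslant3$ and $M\geqslant0$ be integers. For every $r>r_*$ sufficiently close to $r_*$, there are $\gamma>0$ and a radial function $w=R+i\phi$ on $(0,1]\times\R^d$, with $\partial_y^\alpha w$ and $\partial_y^\alpha\partial_sw$ continuous for $|\alpha|\leqslant k$, such that

(a) $e^R\approx\tau^{-\sigma}\jb y^{-n}$;

(b) $|\partial_y^\alpha R|+s|\partial_y^\alpha\phi|\lesssim s^{-r|\alpha|}$ for $1\leqslant|\alpha|\leqslant k$;

(c) $|\nabla^2\phi|\leqslant C_0s^{-1}+Cs^{\gamma-1}$;

(d) $|\partial_y^\alpha\err|\lesssim s^M\jb y^{-M}$ for $|\alpha|\leqslant k$.
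\end{theorem}

\begin{proof}
See Section \ref{sec:approx}.
\end{proof}

\noindent\textbf{Step III.} The linearization of \eqref{eq:v} at $e^w$ is the real-linear equation
\begin{equation}\label{eq:lin}
i\partial_s\zeta+\tfrac12\Delta\zeta=V\zeta+pVe^{i\phi}\Re(e^{-i\phi}\zeta).
\end{equation}
Let $U(s,s')$ be its solution operator. By (a),
\begin{equation}\label{eq:V}
0<V\lesssim s^{2r-2}\jb y^{-2}.
\end{equation}
Since $2r-2<-1$, treating $V$ as a perturbation would lose more than any power of $s'$. The next theorem shows that only a fixed power is lost.

\begin{theorem}\label{thm:lin}
For every integer $m\geqslant1$ there is $L=L(d,p,m)$ such that, for each $w$ as in Theorem \ref{thm:approx} with $k=m+2$,
\[
\|U(s,s')\|_{\Sigma^m\to\Sigma^m}\leqslant C(s')^{-L},\qquad0<s'\leqslant s\leqslant1 .
\]
In particular, $L$ is independent of $M$ and $r$.
\end{theorem}

\begin{proof}
See Section \ref{sec:lin}.
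\end{proof}

\noindent\textbf{Step IV.} We correct $e^w$ to an exact solution. Let $m=2(n+d)$ and
\[
\|\psi\|_{\mathcal X}=\|\jb y^{-n}\psi\|_{\Sigma^m}\approx\sum_{|\alpha|\leqslant m}\|\jb y^{m-n-|\alpha|}\partial^\alpha\psi\|_{L^2}.
\]
The weights are at least $1$ when $|\alpha|\leqslant m/2+d$. So Sobolev's inequality gives $\|\partial^\alpha\psi\|_{L^\infty}\lesssim\|\psi\|_{\mathcal X}$ for $|\alpha|\leqslant m/2$, and Leibniz's rule shows that $\mathcal X$ is an algebra. The function
\[
g(\psi)=|1+\psi|^p(1+\psi)-1-\psi-p\Re\psi
\]
is a convergent power series in $\psi,\bar\psi$ near $0$, starting at degree two. Hence, for $\psi,\psi'$ small in $\mathcal X$,
\begin{equation}\label{eq:g}
\|g(\psi)-g(\psi')\|_{\mathcal X}\lesssim(\|\psi\|_{\mathcal X}+\|\psi'\|_{\mathcal X})\|\psi-\psi'\|_{\mathcal X}.
\end{equation}

By (a), (b) and $\sigma<d/2$, we can enlarge $L=L(d,p,m)\geqslant1$ so that each of the multiplication operators
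\[
e^w:\mathcal X\to\Sigma^m,\qquad e^{-w}:\Sigma^m\to\mathcal X,\qquad V:\mathcal X\to\mathcal X
\]
has norm at most $Cs^{-L}$. Only now do we choose $M=7L+m+d$. We then take $r$ and $w$ from Theorem \ref{thm:approx} with $k=m+2$.

The function $v=e^w+\zeta$ solves \eqref{eq:v} if
\[
\zeta(s)=\mathcal T\zeta(s):=-\int_0^sU(s,s')\Big[e^w\big(iVg(e^{-w}\zeta)+\err\big)\Big](s')\,ds' .
\]
Consider radial $\zeta\in C((0,s_0];\Sigma^m)$ in the unit ball of the norm $\|\zeta\|_*=\sup_ss^{-5L}\|\zeta(s)\|_{\Sigma^m}$. For such $\zeta$ we have $\|e^{-w}\zeta\|_{\mathcal X}\lesssim s^{4L}$. By (d), $\|\err\|_{\mathcal X}\lesssim s^{7L}$. For small $s_0$, Theorem \ref{thm:lin} and \eqref{eq:g} therefore give
\[
\|\mathcal T0\|_*\leqslant Cs_0,\qquad\|\mathcal T\zeta-\mathcal T\zeta'\|_*\leqslant Cs_0\|\zeta-\zeta'\|_* .
\]
If $s_0$ is small enough, $\mathcal T$ has a fixed point, and it satisfies $|e^{-w}\zeta|\leqslant1/2$. Thus $|v|\approx e^R$, which is \eqref{eq:vsize}. Finally, $e^w\in C((0,s_0];\Sigma^{m_0})$ because $n>m_0+d/2$. This proves Theorem \ref{thm:lens}. The next three sections prove the theorems we have used.

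\section{The Linearized Flow (Proof of Theorem \ref{thm:lin})}\label{sec:lin}

We use linearized energies of the type that Chiron and Rousset \cite{CR} employed for the semiclassical NLS. On compact subintervals of $(0,1]$, the coefficients of \eqref{eq:lin} have $m+2$ bounded derivatives in $y$. So the equation is well posed in $\Sigma^m$ and in $\Sigma^{m+2}$. By density we may assume $\zeta(s')\in\Sigma^{m+2}$, which justifies the computations below. We may also assume $\gamma\leqslant\min(r,1-2r)$.

\subsection{The $H^1$ Estimate}
Let $\psi=e^{-w}\zeta$, $\rho=e^{2R}$ and $D_s=\partial_s+\nabla\phi\cdot\nabla$. From \eqref{eq:N} and \eqref{eq:lin},
\begin{gather*}
D_s\psi=-i\mathcal H\psi-\err\psi,\qquad\mathcal H\psi=-\frac1{2\rho}\operatorname{div}(\rho\nabla\psi)+pV\Re\psi,\\
\partial_s\rho+\operatorname{div}(\rho\nabla\phi)=2\rho\Re\err,\qquad D_sV=\Big(\frac{2\beta-2}s-\frac p2\Delta\phi+p\Re\err\Big)V .
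\end{gather*}
Define $E=\int\rho\,\mathcal D\,dy$, where $\mathcal D=\frac12|\nabla\psi|^2+pV(\Re\psi)^2$. Then
\begin{align*}
\frac{dE}{ds}={}&\int\rho\Big(\Re\big(\nabla\bar\psi\cdot\nabla D_s\psi\big)+2pV\Re\psi\,\Re D_s\psi\Big)dy\\
&+\int\rho\Big(-\sum_{j,l}\partial_j\partial_l\phi\,\Re(\partial_j\bar\psi\,\partial_l\psi)+p(D_sV)(\Re\psi)^2+2\mathcal D\Re\err\Big)dy .
\end{align*}
The first line equals $2\Re\int\rho\,\overline{\mathcal H\psi}\,D_s\psi\,dy$, so the part $-i\mathcal H\psi$ of $D_s\psi$ contributes nothing. The part $-\err\psi$ contributes at most $Cs^{r-1}(E+\|\zeta\|_{L^2}^2)$, because $\err$ and $\nabla\err$ are bounded and $\sqrt V\lesssim s^{r-1}$. The second line is controlled by (c) and (d). Moreover,
\[
\frac d{ds}\|\zeta\|_{L^2}^2=-2p\int\rho V\Re\psi\Im\psi\,dy\lesssim s^{r-1}E^{1/2}\|\zeta\|_{L^2}.
\]
Therefore
\begin{equation}\label{eq:gron}
\frac d{ds}\big(E+\|\zeta\|_{L^2}^2\big)\leqslant\big(C_1s^{-1}+Cs^{\gamma-1}\big)\big(E+\|\zeta\|_{L^2}^2\big).
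\end{equation}
The constant that depends on $r$ multiplies an integrable function of $s$, so it does not affect the exponent.

Set $z=e^{-i\phi}\zeta$. Since $\rho|\nabla\psi|^2=|\nabla z-z\nabla R|^2$, we have
\[
s\|z\|_{H^1}^2\lesssim E+\|\zeta\|_{L^2}^2\lesssim s^{-2}\|z\|_{H^1}^2 .
\]
Thus \eqref{eq:gron} gives the case $j=1$ of
\begin{equation}\label{eq:Hj}
\|z(s)\|_{H^j}\leqslant C(s')^{-L}\|z(s')\|_{H^j}.
\end{equation}

\subsection{Higher Derivatives}
The function $z$ solves
\[
D_sz=-i\big(-\tfrac12\Delta z+pV\Re z\big)-\big(\tfrac12\Delta\phi+iQ\big)z,\qquad Q=\tfrac12\big(\Delta R+|\nabla R|^2\big)+\Im\err,
\]
and $|Q|\lesssim s^{-2r}\leqslant s^{\gamma-1}$. Assume \eqref{eq:Hj} for some $1\leqslant j<m$. For $|\alpha|=j$, the derivative $z_\alpha=\partial^\alpha z$ solves
\[
D_sz_\alpha=-i\big(-\tfrac12\Delta z_\alpha+pV\Re z_\alpha\big)+f_\alpha,
\]
where
\[
f_\alpha=-[\partial^\alpha,\nabla\phi\cdot\nabla]z-ip[\partial^\alpha,V]\Re z-\partial^\alpha\big((\tfrac12\Delta\phi+iQ)z\big).
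\]
The commutator with $V$ contains at most $j-1$ derivatives of $z$. Hence
\begin{align*}
\|f_\alpha\|_{L^2}&\leqslant Cs^{-L}\|z\|_{H^j},\\
\|\nabla f_\alpha\|_{L^2}&\leqslant C_1\big(\|\nabla^2\phi\|_{L^\infty}+\|Q\|_{L^\infty}\big)\|\nabla^{j+1}z\|_{L^2}+Cs^{-L}\|z\|_{H^j}.
\end{align*}

Differentiate
\[
E_j=\sum_{|\alpha|=j}\int\Big(\tfrac12|\nabla z_\alpha|^2+pV(\Re z_\alpha)^2\Big)dy .
\]
As before, the term $-i(-\frac12\Delta z_\alpha+pV\Re z_\alpha)$ contributes nothing. After an integration by parts, the transport term contributes at most $C_1\|\nabla^2\phi\|_{L^\infty}E_j$ to the gradient part. The remaining terms that contain $V$ or $\partial_sV$ are at most $Cs^{-L}\|z\|_{H^j}\|z\|_{H^{j+1}}$. By the Cauchy--Schwarz inequality,
\[
\frac{dE_j}{ds}\leqslant\big(C_1s^{-1}+Cs^{\gamma-1}\big)E_j+Cs^{-L}\|z\|_{H^j}^2 .
\]
Gr\"onwall's inequality gives \eqref{eq:Hj} for $j+1$. By (b), the same estimates hold for $\zeta$ with a larger $L$.

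\subsection{Moments}
For $1\leqslant j\leqslant m$, equation \eqref{eq:lin} and \eqref{eq:V} give
\begin{align*}
\frac d{ds}\|\jb y^j\zeta\|_{L^2}&\lesssim\|\jb y^{j-1}\nabla\zeta\|_{L^2}+s^{-2}\|\jb y^{j-1}\zeta\|_{L^2}\\
&\lesssim\|\jb y^j\zeta\|_{L^2}+\|\zeta\|_{H^j}+s^{-2}\|\jb y^{j-1}\zeta\|_{L^2}.
\end{align*}
An induction on $j$ finishes the proof of Theorem \ref{thm:lin}.

\section{The Self-Similar Profile (Proof of Theorem \ref{thm:profile})}\label{sec:profile}

In this section and the next, $\xi=|Y|$, $x=\ln\xi$, and a prime means $d/dx$. We use the unknowns $W,\Gamma$ defined by
\[
\nabla\Phi_0=(r-W)Y,\qquad\frac p2e^{pP_0}=\xi^2\Gamma,
\]
and we abbreviate
\begin{gather*}
\theta=2P_0',\qquad D=\Gamma-W^2,\qquad W_0=\frac{(\ell+d)r}d-1,\qquad A(W)=d(W_0-W),\\
\begin{aligned}
q(W)&=WA(W)-(r-W)(1-r+W)\\
&=-(d-1)W^2+\big((\ell-1)r-(d-1)(1-r)\big)W-r(1-r).
\end{aligned}
\end{gather*}
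The first profile equation is $W'=A-W\theta$. The radial derivative of the second is $WW'+\theta\Gamma=(r-W)(1-r+W)$. Together with the definition of $\Gamma$, these give the autonomous system
\begin{equation}\label{eq:ode}
W'=A-W\theta,\qquad\Gamma'=2\Gamma\Big(\frac\theta\ell-1\Big),\qquad\theta D=-q(W).
\end{equation}
Conversely, a solution of \eqref{eq:ode} with $\Gamma>0$ yields a profile. The constant of integration in $\Phi_0$ is fixed by
\begin{equation}\label{eq:Phi0}
(1-2r)\Phi_0=\xi^2\Big(-r(r-W)+\frac12(r-W)^2+\frac2p\Gamma\Big).
\end{equation}

The system is singular on the sonic line $D=0$. From \eqref{eq:ode},
\begin{equation}\label{eq:Dprime}
D'=-2(\Gamma+WA)+2\theta(\Gamma/\ell+W^2).
\end{equation}
Multiplying by $D$ produces the polynomial vector field
\begin{equation}\label{eq:field}
\dot W=AD+Wq,\qquad\dot D=-2(\Gamma+WA)D-2q(\Gamma/\ell+W^2),\qquad\Gamma=D+W^2,
\end{equation}
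along which $\dot x=D$. The standard facts on ordinary differential equations used below are in \cite{CL}.

\subsection{The Sonic Point}
At $r=r_*$ one computes
\[
q(W)=-(d-1)(W-W_*)^2,\qquad W_*=\frac{\sqrt\ell-1}\delta,\qquad A(W_*)=\frac{\sqrt\ell\,(d-\sqrt\ell)}\delta .
\]
Since $d<\ell<d^2$, we have $0<W_*<r_*$ and $0<A(W_*)<\ell W_*$.

The quotient $((\ell-1)r-(d-1)(1-r))/\sqrt{r(1-r)}$ is strictly increasing in $r$. So for $r$ slightly larger than $r_*$, the polynomial $q$ has two roots $W_-<W_+$ near $W_*$, and
\begin{equation}\label{eq:signs}
0<W_+<r,\qquad0<A(W_+)<\ell W_+,\qquad q_W(W_+)<0 .
\end{equation}
In particular $W_+<W_0$. Also $q_W(W_+)\to0$ as $r\downarrow r_*$.

The Jacobian of \eqref{eq:field} at the equilibrium $O=(W_+,0)$ is
\[
\begin{pmatrix}Wq_W&A\\-2W^2q_W(1+1/\ell)&-2W(W+A)\end{pmatrix}.
\]
As $r\downarrow r_*$, its trace tends to a negative number. Its determinant $2W^2q_W(A/\ell-W)$ is positive and tends to zero. Thus $O$ is a stable node, with eigenvalues $-e_2<-e_1<0$, and
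\[
\kappa:=e_2/e_1\to\infty\quad\text{as }r\downarrow r_* .
\]
We take $r$ so close to $r_*$ that $\kappa>K+2$.

Both off-diagonal entries of the Jacobian are positive. So the eigenvector of $-e_1$ has a positive slope $c_1$ in the $(W,D)$ plane, and the eigenvector of $-e_2$ has a negative slope. An orbit converging to $O$ is tangent to one of the two. If it converges within $\{(W-W_+)D>0\}$, it therefore has limiting slope $c_1$.

\subsection{The Subsonic Branch}
In the variables $(W,Z)$ with $Z=1/\Gamma$, the system is
\[
W'=A-W\theta,\qquad Z'=2Z(1-\theta/\ell),\qquad\theta=-\frac{qZ}{1-W^2Z}.
\]
It has an analytic saddle at $(W_0,0)$, with eigenvalues $-d$ and $2$. The unstable manifold gives a solution that is analytic in $\xi^2$:
\[
(W,Z)=(W_0,0)+c\,\xi^2\Big(\frac{W_0q(W_0)}{d+2},1\Big)+O(\xi^4),\qquad c>0 .
\]
The corresponding $P_0,\Phi_0$ are analytic near $Y=0$. Since $q(W_0)<0$, this solution enters the region $\Omega=\{W_+<W<W_0,\ D>0\}$.

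Away from the corner $O$, the field \eqref{eq:field} points into $\Omega$. Indeed,
\[
\dot W=Wq<0\ \text{ on }W=W_0,\qquad\dot W=AD>0\ \text{ on }W=W_+,\qquad\dot D>0\ \text{ on }D=0 .
\]
Also $\dot D<0$ for large $D$, so the forward orbit is bounded. An equilibrium with $D>0$ would need $\theta=\ell$ and $A=\ell W$, which \eqref{eq:signs} excludes for $W\geqslant W_+$. Thus $O$ is the only equilibrium in $\overline\Omega$, and $\Omega$ contains no periodic orbit.

By the Poincar\'e--Bendixson theorem and the stability of $O$, the orbit converges to $O$. It arrives at a finite value of $x$, because $D$ decays exponentially along \eqref{eq:field}. After a translation in $x$, this value is $0$.

\subsection{The Supersonic Branch}
Start the flow \eqref{eq:field} at $(W_+,-\varepsilon)$. For small $\varepsilon>0$ the orbit converges to $O$, and it stays in a neighborhood of $O$ where $W>W_-$, $A>0$ and $\Gamma>0$. It enters the quadrant $\{W<W_+,\ D<0\}$ and remains there, because $\dot W<0$ on one edge and $\dot D<0$ on the other. Since $\dot x=D<0$, the reversed orbit solves \eqref{eq:ode} on an interval $(0,x_1]$. It leaves $O$ at $x=0$ and reaches $(W_+,-\varepsilon)$ at $x=x_1$.

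Continue this solution beyond $x_1$. As long as $W\geqslant W_+$ and $D<0$, we have $\theta\leqslant0$ and hence $\Gamma'\leqslant-2\Gamma$. On $W=W_+$ we have $W'=A>0$. So the inequalities $W>W_+$ and $D\leqslant-\varepsilon$ persist. Next,
\begin{equation}\label{eq:Wfar}
W'=\frac{W(r-W)(1-r+W)-\Gamma A}{W^2-\Gamma}.
\end{equation}
Since $\Gamma<1$ and $-A\leqslant dW$, the right hand side is negative for $W\geqslant d+1$. Hence the solution is global, with $W\leqslant d+1$ and $\Gamma\to0$. Equation \eqref{eq:Wfar} then gives $W\to r$.

It follows that $\theta\to q(r)/r^2=-2\sigma/r$ and $\Gamma'/\Gamma\to-2\beta/r$. Also
\[
(W-r)'=-\big(r^{-1}+o(1)\big)(W-r)+O(\Gamma).
\]
As $0<\beta<1$, we obtain $|W-r|+\Gamma\lesssim\xi^{-\beta/r}$. The functions $W-r$, $\Gamma$, $\theta+2\sigma/r$ and all their $x$-derivatives are smooth functions of $(W,\Gamma)$ that vanish at $(r,0)$. So they obey the same bound. With \eqref{eq:Phi0} and $P_0'=\theta/2$, this proves the estimates at infinity in Theorem \ref{thm:profile}.

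\subsection{Regularity at the Sonic Point}
Let $X=W-W_+$. The two branches reach $O$ with slope $c_1$, one from $X>0$ and the other from $X<0$. Along them write $D=X(c_1+h)$, so that $h\to0$ at $O$. Then
\[
\dot X=X\big(-e_1+A(W_+)h+O(X)\big).
\]
So near $O$ we can regard $h$ as a function of $X\ne0$. Dividing the two equations in \eqref{eq:field}, we find
\[
Xh_X=F(X,h),\qquad F(0,h)=\frac{e_2h}{e_1-A(W_+)h}-h,
\]
with $F$ analytic near the origin.

Since $F_h(0,0)=\kappa-1>K+1$, there is a polynomial $h_K$ with $h_K(0)=0$ that solves this equation up to $O(X^{K+1})$. The quotient $\tilde h=(h-h_K)/X^{K+1}$ satisfies
\[
X\tilde h_X=\big(G(X,h-h_K)-K-1\big)\tilde h+f(X),
\]
where $G$ and $f$ are analytic and $G(0,0)=\kappa-1$. The coefficient of $\tilde h$ has a positive limit, so $\tilde h$ stays bounded as $X\to0$ from either side. Applying $X\partial_X$ repeatedly shows that every $(X\partial_X)^j\tilde h$ is bounded. Hence $\partial_X^j(h-h_K)=O(|X|^{K+1-j})$, and $h$ is $C^K$ across $X=0$.

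Now $\theta=-(q/X)/(c_1+h)$ and $X'=\dot X/D$ are $C^K$ functions of $X$, and $X'=-e_1/c_1\neq0$ at $X=0$. We conclude that, as functions of $x$,
\begin{equation}\label{eq:sonicreg}
W,\ \Gamma,\ P_0,\ \Phi_0\in C^{K+1},\qquad\theta\in C^K,\qquad D'(0)=-e_1 .
\end{equation}

\subsection{The Uniform Lipschitz Bound}
Differentiating $\theta D=-q$ and using \eqref{eq:Dprime}, we get
\[
D\theta'=-q_W(A-W\theta)+2\theta WA-2\theta^2W^2+2\Gamma\theta(1-\theta/\ell).
\]
Along the profile, $W_*/2\leqslant W\leqslant d+1$. So there is $\Theta\geqslant\ell$, depending only on $d$ and $p$, such that the right hand side is negative whenever $|\theta|\geqslant\Theta$. We consider three ranges.

For $x<0$ we have $D>0$, $\theta>0$ and $\theta(-\infty)=0$. Hence $\theta\leqslant\Theta$.

For $0<x<x_1$ we have $D<0$ and $\theta>0$. If $\theta$ were at least $\Theta$ somewhere, it would increase from then on, contradicting $\theta(x_1)=0$.

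For $x>x_1$ we have $\theta<0$, and $\theta'>0$ wherever $\theta=-\Theta$. Hence $\theta\geqslant-\Theta$.

Thus $|\theta|\leqslant\Theta$ everywhere. The eigenvalues of $\nabla^2\Phi_0$ are $r-W$ and $r-W-A+W\theta$. They are bounded independently of $r$ and $K$, and Theorem \ref{thm:profile} follows.

\section{The Approximate Solution (Proof of Theorem \ref{thm:approx})}\label{sec:approx}

We choose the parameters in the following order. Take an integer $j_0$ with $j_0\beta/2\geqslant M+2+k$, and set $k_0=k+2j_0+2$. Take an integer $J\geqslant1$ with $(J+1)(2-4r_1)\geqslant j_0+k_0+2$, and set $K=k_0+3J+2$. Finally take $r$ and the profile from Section \ref{sec:profile}. Then
\begin{equation}\label{eq:Nlarge}
N:=(J+1)\lambda\geqslant j_0+k_0+2 .
\end{equation}

\subsection{Expansion in the Quantum Pressure}
Substitute $(P,\Phi)=\sum_js^{j\lambda}(P_j,\Phi_j)$ into \eqref{eq:ss}. With $\mu=j\lambda$, the equations at order $j\geqslant1$ are
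\begin{equation}\label{eq:order}
\begin{split}
(\mu-W\partial_x)P_j+\frac1{2\xi^2}\big(\Phi_j''+(d-2+\theta)\Phi_j'\big)&=F_j,\\
(\mu+2r-1-W\partial_x)\Phi_j+2\xi^2\Gamma P_j&=G_j .
\end{split}
\end{equation}
The sources are
\begin{align*}
F_j&=-\sum_{i=1}^{j-1}\nabla P_i\cdot\nabla\Phi_{j-i},\\
G_j&=-\frac12\sum_{i=1}^{j-1}\nabla\Phi_i\cdot\nabla\Phi_{j-i}-e^{pP_0}\Pi_j+\frac12\Delta P_{j-1}+\frac12\sum_{i=0}^{j-1}\nabla P_i\cdot\nabla P_{j-1-i},
\end{align*}
where $\Pi_j$ is the coefficient of $\epsilon^j$ in $\exp\big(p\sum_{i=1}^{j-1}\epsilon^iP_i\big)$.

\begin{lemma}\label{lem:corr}
For $1\leqslant j\leqslant J$, system \eqref{eq:order} has a radial solution in $C^{K-3j}(\R^d)$ which is analytic off $|Y|=1$. For $|Y|\geqslant2$ and every $\alpha$,
\[
|\partial^\alpha P_j|\lesssim|Y|^{\mu/r-|\alpha|},\qquad|\partial^\alpha\Phi_j|\lesssim|Y|^{2+(\mu-\beta)/r-|\alpha|}.
\]
\end{lemma}

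\begin{proof}
We use induction on $j$, and we define $P_j$ by the second equation in \eqref{eq:order}. Put $\mu_1=\mu+2W\theta/\ell$ and $\mu_2=\mu+2r-1$. Since $(\xi^2\Gamma)'=(2\theta/\ell)\xi^2\Gamma$, the first equation is equivalent to
\begin{equation}\label{eq:second}
\Gamma\big(\Phi_j''+(d-2+\theta)\Phi_j'\big)-(\mu_1-W\partial_x)(\mu_2-W\partial_x)\Phi_j=2\xi^2\Gamma F_j-(\mu_1-W\partial_x)G_j .
\end{equation}
The right hand side is $C^{K-3j}$. The left hand side is $D\Phi_j''+b\Phi_j'-\mu_1\mu_2\Phi_j$, where
\[
b=\Gamma(d-2+\theta)+(\mu_1+\mu_2)W-WW' .
\]

\emph{At the origin.} After division by $\Gamma$, the equation is $\Phi_j''+(d-2)\Phi_j'=0$ up to coefficients and a source that are analytic in $\xi^2$ and vanish at $\xi=0$. The indicial roots are $0$ and $2-d$. So the Frobenius method gives a solution analytic in $\xi^2$, and it extends to $\xi<1$.

\emph{At the sonic point.} Here $\Gamma=W^2$ and $q_W=A-(d-2)W+1-2r$. Using \eqref{eq:Dprime}, \eqref{eq:sonicreg} and the trace of the Jacobian at $O$, we find
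\begin{align*}
b(0)&=2\mu W+2\theta W^2(1+1/\ell)-Wq_W\\
&=2\mu W-e_1+2W(W+A)-Wq_W=2\mu W_++e_2 .
\end{align*}
Multiply \eqref{eq:second} by the $C^K$ function $x/D$. It takes the form $x\Phi_j''=a_1\Phi_j'+a_0\Phi_j+f$, with $a_1(0)=b(0)/e_1>\kappa>K$. By Lemma \ref{lem:cross} in Appendix II, $\Phi_j$ extends across $x=0$ as a $C^{K-3j+1}$ solution. It then extends to all $x>0$, and $P_j\in C^{K-3j}$.

\emph{At infinity.} We have $e^{pP_0}\approx\xi^{2-2\beta/r}$ and $(j-1)\lambda/r-2=2+(\mu-2)/r$. So the induction hypothesis gives
\[
F_j=O(\xi^{(\mu-\beta)/r}),\qquad G_j=O(\xi^{2+(\mu-2\beta)/r}),
\]
and the same bounds hold for all their $x$-derivatives. The operator in \eqref{eq:second} converges to
\[
-(\mu+2r-2\beta-r\partial_x)(\mu+2r-1-r\partial_x).
\]
Its characteristic roots, and the growth exponent of the source, are all smaller than $2+(\mu-\beta)/r$. Hence $\Phi_j$ and $\Phi_j'$ are $O(\xi^{2+(\mu-\beta)/r})$. The equation gives the same bound for the higher derivatives.

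The first equation in \eqref{eq:order} now reads
\[
P_j'=\big(\mu/r+O(\xi^{-\beta/r})\big)P_j+O(\xi^{(\mu-\beta)/r}).
\]
So $P_j=O(\xi^{\mu/r})$, and differentiation gives the same bound for its $x$-derivatives.
\end{proof}

\subsection{Localization}
For $0<s\leqslant1$ define
\[
\Lambda=s^r+|y|,\qquad\omega=\tau^{2r-\beta}s^{\beta-1},\qquad\eta=s\omega/\Lambda^2 .
\]
Since $s\leqslant\tau\leqslant1$, we have
\begin{equation}\label{eq:weights}
\Lambda\approx\tau^r\jb y,\qquad\eta\approx(s/\tau)^\beta\jb y^{-2},\qquad1\leqslant\tau^{-\lambda}\leqslant\omega^2\leqslant s^{-2}.
\end{equation}

\begin{notation}
We write $f=O_l(B)$ if $\partial_y^\alpha f$ is continuous and $|\partial_y^\alpha f|\lesssim B\Lambda^{-|\alpha|}$ for $|\alpha|\leqslant l$. We write $f\in S_l(B)$ if $\Re f=O_l(B)$ and $\Im f=O_l(\omega B)$. We call $w=R+i\phi$ admissible of order $l$ if
\[
e^R\approx\tau^{-\sigma}\jb y^{-n},\qquad\nabla R=O_{l-1}(\Lambda^{-1}),\qquad\phi=O_l(\omega).
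\]
\end{notation}

\begin{lemma}\label{lem:gain}
Let $w$ be admissible of order $l\geqslant2$, and let $\tilde w\in S_l(B)$ with $B\lesssim1$. Then $w+\tilde w$ is admissible of order $l$, and
\[
s\cN(w)\in S_{l-2}(\eta),\qquad s\big(\cN(w+\tilde w)-\cN(w)\big)\in S_{l-2}(\eta B).
\]
\end{lemma}

\begin{proof}
Admissibility of $w+\tilde w$ is immediate. Since $np>2$ and $p\sigma=2\beta-2r$, we have $V=O_l(\omega^2\Lambda^{-2})$. By \eqref{eq:N} and $\omega\geqslant1$, the real part of $\cN(w)$ is $O_{l-2}(\omega\Lambda^{-2})$ and the imaginary part is $O_{l-2}(\omega^2\Lambda^{-2})$. Each term of the difference has one more factor $B$. For the potential term this follows from $e^{p\Re\tilde w}-1=O_l(B)$.
\end{proof}

On $|y|\leqslant2$ let $w^{\rm in}=\sum_{j=0}^Jw_j$, where
\[
w_0=-\sigma\ln s+P_0(Y)+is^{2r-1}\Phi_0(Y),\qquad w_j=s^{j\lambda}\big(P_j(Y)+is^{2r-1}\Phi_j(Y)\big)\quad(j\geqslant1).
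\]
In this region $\jb Y\approx(\tau/s)^r$. By Theorem \ref{thm:profile} and Lemma \ref{lem:corr}, $w_0$ is admissible of order $k_0+2$ there, and $w_j\in S_{k_0+2}(\tau^{j\lambda})$ for $j\geqslant1$.

Expand $s\err(w^{\rm in})$ as in \eqref{eq:order}, assigning order $j$ to $w_j$ and one extra order to the quantum pressure. As in the proof of Lemma \ref{lem:gain}, a term of order $i$ in $s\cN(w^{\rm in})$ lies in $S_{k_0}(\tau^{i\lambda}\eta)$. For the quantum pressure this uses $1\leqslant\tau^\lambda\omega^2$. For the exponential it uses Taylor's formula with remainder. All terms of order at most $J$ cancel by construction. Therefore
\[
s\err(w^{\rm in})\in S_{k_0}(\tau^N\eta)\quad\text{on }|y|\leqslant2 .
\]

Fix a smooth radial function $0\leqslant\chi\leqslant1$ that equals $1$ on $|y|\leqslant1$ and is supported in $|y|<2$. Define
\[
w^{(1)}=\chi w^{\rm in}-(1-\chi)\,n\ln\jb y .
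\]
This function is admissible of order $k_0+2$. On $|y|\geqslant1$ we have $\tau=1$ and
\[
s\err(w^{(1)})=\chi\big(s\cN(w^{\rm in})+s\err(w^{\rm in})\big)-s\cN(w^{(1)}),
\]
which lies in $S_{k_0}(\eta)$ by Lemma \ref{lem:gain}. So on all of $\R^d$,
\begin{equation}\label{eq:first}
s\err(w^{(1)})\in S_{k_0}(\tau^N\eta).
\end{equation}

\subsection{Iteration in the Far Field}
The error \eqref{eq:first} has high order in $s$ in the core, where $\tau\approx s$, but not yet where $|y|\approx1$. We improve it by integrating in $s$. Choose $\beta'\in[\beta/2,\beta]$ such that $j\beta'\neq1-\beta$ for every integer $j$, and set
\[
B_j=\tau^N(s/\tau)^{j\beta'}\jb y^{-2j}.
\]

\begin{lemma}\label{lem:int}
Let $j\leqslant j_0$ and $l\leqslant k_0$. If $f\in S_l(B_j)$ is radial, there is a radial $\tilde w\in S_l(B_j)$ with $s\partial_s\tilde w=f$.
\end{lemma}

\begin{proof}
Let $\tilde f$ be the real or the imaginary part of $f$. By \eqref{eq:weights}, its bound has the form
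\[
|\partial_y^\alpha\tilde f|\lesssim s^{a}\tau^{a_\alpha}\jb y^{-2j-|\alpha|}.
\]
Here $a=j\beta'$ for the real part and $a=j\beta'+\beta-1$ for the imaginary part, so $a\neq0$. By \eqref{eq:Nlarge}, $a_\alpha>0$ and $a+a_\alpha>0$.

If $a>0$, take $\int_0^s\tilde f(s',y)\,ds'/s'$. It obeys the same bound, since $\tau$ is nondecreasing in $s$.

If $a<0$, put $\chi_{s'}(y)=\chi(y/(s')^r)$ and take
\[
\int_0^s\chi_{s'}\tilde f(s',y)\frac{ds'}{s'}-\int_s^1(1-\chi_{s'})\tilde f(s',y)\frac{ds'}{s'} .
\]
The cutoff is $O_l(1)$. In the first integral $\tau(s',y)\approx s'$, and the integral vanishes unless $\tau(s,y)\approx s$. It obeys the bound because $a+a_\alpha>0$. In the second integral $\tau(s',y)\approx\tau(s,y)$, and the bound follows from $a<0$.
\end{proof}

We claim that for $1\leqslant j\leqslant j_0$ there is a radial $w^{(j)}$, admissible of order $k_0-2j+2$, such that
\[
s\err(w^{(j)})\in S_{k_0-2j}(B_j).
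\]
For $j=1$ this is \eqref{eq:first}. Given $w^{(j)}$, Lemma \ref{lem:int} provides $\tilde w\in S_{k_0-2j}(B_j)$ with $\partial_s\tilde w=-\err(w^{(j)})$. Set $w^{(j+1)}=w^{(j)}+\tilde w$. Its error is $\cN(w^{(j)})-\cN(w^{(j)}+\tilde w)$. Since $\eta B_j\lesssim B_{j+1}$, Lemma \ref{lem:gain} completes the induction.

Take $w=w^{(j_0)}$. Properties (a) and (b) follow from admissibility and \eqref{eq:weights}. Since $N\geqslant j_0\beta'$, we have $B_{j_0}\leqslant s^{j_0\beta'}\jb y^{-2j_0}$. Hence, for $|\alpha|\leqslant k$,
\[
|\partial_y^\alpha\err|\lesssim s^{j_0\beta'-2-r|\alpha|}\jb y^{-2j_0}\leqslant s^M\jb y^{-M},
\]
which is (d). The continuity of $\partial_y^\alpha\partial_sw$ follows from $\partial_sw=\cN(w)+\err$.

It remains to check (c). On $|y|\geqslant1$, admissibility gives $|\nabla^2\phi|\lesssim s^{\beta-1}$. On $|y|\leqslant1$ we have $w-w_0\in S_2(\tau^\lambda)$, so
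\[
|\nabla^2\phi|\leqslant s^{-1}|\nabla^2\Phi_0|+Cs^{-1}(s/\tau)^\beta\tau^\lambda\leqslant C_0s^{-1}+Cs^{\gamma-1},\qquad\gamma=\min(\beta,\lambda).
\]
This proves Theorem \ref{thm:approx}.

\section{Conclusion}

We have answered Problem \ref{prob} in the negative in every dimension $d\geqslant3$, for the powers \eqref{eq:range}. These include long range powers, the critical power $2/d$, and short range powers. In the short range case, a regular and localized solution can converge in $L^2$ to a free wave while a core of radius $t^{1-r}=o(t)$ remains nonlinear for all time.

The result has three limits. It does not cover $d\leqslant2$ or $p\geqslant4/(d+2\sqrt{d-1})$; at that power $r_*=1/2$, and the quantum pressure is no longer of lower order. The data have arbitrarily high but finite regularity and decay, and we do not claim that they can be taken in the Schwartz class. Finally, we make no assertion about the stability or genericity of these solutions.

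\section{Appendix I: Proof of Corollary \ref{cor}}\label{sec:app1}

Integrating \eqref{eq:pointwise} over $|x|\leqslant t^{1-r}$ gives
\[
t^{d(\frac12-\frac1q)}\|u(t)\|_{L^q}\gtrsim t^{\sigma-dr/q}.
\]
The right hand side is unbounded for $q>dr/\sigma$. Also $p\nu=2r<1$. This proves (a).

Let $p>2/d$. Then \eqref{eq:scatter} holds by \cite{TY}, since $u_0\in\Sigma^1$. With the unitary Fourier transform, the stationary phase asymptotics of the free flow give
\[
t^{d/2}|u(t,ty)|\to|\widehat{u_+}(y)|\quad\text{in }L^2(dy).
\]
The convergence holds almost everywhere along a sequence of times. So \eqref{eq:pointwise} yields $|\widehat{u_+}(y)|\approx|y|^{-\sigma/r}$ for almost every $|y|\leqslant1$. In particular $u_+\notin L^1$.

Finally, $s_c=2/p-d/2$ lies in $(0,d/2)$. If $|x|^{s_c}u_+\in L^2$, Sobolev's inequality would give $\widehat{u_+}\in L^{q_c}$ with $d/q_c=d-2/p$. This is impossible, because
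\[
\frac\sigma r=\frac d{2r}-\frac2p>d-\frac2p .
\]
This proves (b).

\section{Appendix II: Crossing a Regular Singular Point}

\begin{lemma}\label{lem:cross}
Let $l\geqslant1$. Let $a_0,a_1,f$ be $C^l$ near $x=0$, with $a_1(0)>l$. Then every solution of
\[
x\Phi''=a_1\Phi'+a_0\Phi+f
\]
on a left neighborhood of $0$ extends to a $C^{l+1}$ solution on a full neighborhood of $0$.
\end{lemma}

\begin{proof}
Put $a=a_1(0)$ and
\[
I(x)=|x|^a\exp\int_0^x\frac{a_1(t)-a}t\,dt .
\]
The exponential factor is $C^l$. On $0<\pm x\leqslant x_0$, the solutions of $x\Psi'=a_1\Psi+h$ are
\begin{equation}\label{eq:var}
\Psi(x)=I(x)\Big(c_\pm+\int_{\pm x_0}^x\frac{h(t)}{tI(t)}\,dt\Big).
\end{equation}
The part involving $h$ is bounded at $x$ by $C$ times the supremum of $|h|$ between $\pm x_0$ and $x$. The constant is uniform for small $x_0$.

We first claim that if $h\in C^j$ with $0\leqslant j\leqslant l$, then $\Psi$ extends to a $C^j$ function, whatever $c_\pm$ are. Dividing by the exponential factor reduces the claim to the case $a_1\equiv a$. Since $a>j$, we can subtract a polynomial solution corresponding to the Taylor polynomial of $h$. We may thus assume $h^{(i)}=o(|x|^{j-i})$ for $i\leqslant j$. Then \eqref{eq:var} gives $\Psi=o(|x|^j)$. The identities
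\[
x\Psi^{(i+1)}=(a-i)\Psi^{(i)}+h^{(i)}
\]
give $\Psi^{(i)}=o(|x|^{j-i})$ for $i\leqslant j$, which proves the claim.

Now apply \eqref{eq:var} with $\Psi=\Phi'$ and $h=a_0\Phi+f$. For $-x_0<x<0$,
\[
\sup_{[-x_0,x]}|\Phi'|\leqslant C\Big(1+|\Phi(-x_0)|+|\Phi'(-x_0)|+x_0\sup_{[-x_0,x]}|\Phi'|\Big).
\]
For small $x_0$ it follows that $\Phi'$ is bounded, so the limit $\Phi(0-)$ exists. On $(0,x_0]$, solve $\Phi(x)=\Phi(0-)+\int_0^x\Psi\,dt$, where $\Psi$ is given by \eqref{eq:var} with $c_+=0$. For small $x_0$ this is a contraction on $C([0,x_0])$.

The resulting function $\Phi$ is continuous across $0$. If $\Phi\in C^j$ with $j\leqslant l$, then $h\in C^j$, and the claim gives $\Phi\in C^{j+1}$. The lemma follows by induction.
\end{proof}

\end{document}
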